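# Statistical properties of fast-slow partially hyperbolic diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study diffeomorphisms $F_\varepsilon(x,\theta)=(f(x,\theta),\theta+\varepsilon\omega(x,\theta))$ whose fast maps $f(\cdot,\theta)$ are transitive Anosov diffeomorphisms of a manifold of any dimension. For an open and dense set of $\omega$ and every small $\varepsilon$ there are finitely many physical measures, each exponentially mixing up to a period. Nothing is assumed about the centre Lyapunov exponent. Correlations decay at a rate of order $\varepsilon$ if the averaged system has one sink, and of order $\varepsilon^2$ if it has no equilibria or is trivial. The same proof shows that every smooth map near a generic circle extension of an Anosov diffeomorphism has a unique, exponentially mixing physical measure.

## 1. Introduction and statement of the result

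Averaging theory describes the slow variable of a chaotic fast-slow system over long but finite times [8, 17]. It does not determine the physical measures or their rate of mixing, because these depend on arbitrarily small scales in the centre direction.

Such questions have been answered for a model in which the fast motion is an expanding circle map. De Simoi and Liverani [5] treated the case of mostly contracting centre. De Simoi, Fernando and Fleming-Vázquez [4] treated the mostly expanding case. With one sink, both papers obtain the rate $\varepsilon/\log\varepsilon^{-1}$. Castorrini and Liverani [3] found finitely many physical measures without a sign condition, but with no bound on the rate. The last section of [4] proposes the rate $\varepsilon$ for one sink, and $\varepsilon^2$ when the averaged system has no equilibria or is trivial.

The systems that motivate this model are invertible. For them the stable foliation is only Hölder continuous, so there is no smooth quotient on which to use transversality. This paper treats the invertible case, in every dimension, and obtains the proposed rates there.

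### 1.1. A first version of the main result

Let $M$ be a compact connected manifold and $\mathbb T=\mathbb R/\mathbb Z$. Let $f\in C^\infty(M\times\mathbb T,M)$ be such that each $f_\theta=f(\cdot,\theta)$ is a transitive Anosov diffeomorphism. We assume that there is a continuous family of homeomorphisms $h_\theta$, $\theta\in\mathbb T$, with $h_\theta f_0=f_\theta h_\theta$. This is automatic if all the $f_\theta$ are $C^1$-close to one map. For $\omega\in C^\infty(M\times\mathbb T,\mathbb R)$ put
$$F_\varepsilon(x,\theta)=(f(x,\theta),\ \theta+\varepsilon\omega(x,\theta)),\qquad \bar\omega(\theta)=\int\omega(\cdot,\theta)\,dm_\theta,$$
where $m_\theta$ is the SRB measure of $f_\theta$.

**Main Theorem.** *There is an open and dense set $\Omega^*\subset C^\infty(M\times\mathbb T,\mathbb R)$ such that the following holds for $\omega\in\Omega^*$ and all sufficiently small $\varepsilon>0$. Some iterate of $F_\varepsilon$ has finitely many physical measures. Their basins cover Lebesgue-almost every point, and each of them is exponentially mixing for $C^1$ observables.*

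*In each case below $F_\varepsilon$ has a unique physical measure $\nu_\varepsilon$. For $\mathfrak m=\mathrm{Leb}$ and for $\mathfrak m=\nu_\varepsilon$,*
$$|\mathfrak m(A\cdot B\circ F_\varepsilon^n)-\mathfrak m(A)\nu_\varepsilon(B)|\le C_\varepsilon\|A\|_{C^1}\|B\|_{C^1}e^{-c_\varepsilon n}.\tag{1.1}$$

- *(a) If $\bar\omega$ has exactly two zeros, both non-degenerate, then $c_\varepsilon=c\,\varepsilon$ and $C_\varepsilon=\varepsilon^{-C}$.*
- *(b) If $\bar\omega$ has no zeros, or vanishes identically, then $c_\varepsilon=c\,\varepsilon^2$ and $C_\varepsilon=C$.*
- *(c) If every $f_\theta$ has invariant measures giving $\omega(\cdot,\theta)$ positive and negative mean, then $c_\varepsilon=e^{-C/\varepsilon}$ and $C_\varepsilon=C$.*

*The constants $c,C>0$ do not depend on $\varepsilon$.*

### 1.2. A more precise statement

Freezing $\theta$ gives the skew product $\Phi_\theta(x,y)=(f_\theta(x),y+\omega(x,\theta))$ of $M\times\mathbb R$. Let $E^s$ and $E^u$ be its strong bundles. Our only non-degeneracy assumption is the following.

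**(A0)** There is $r_0$ such that, for every $\theta$, every $C^{r_0}$ vector field defined along an open piece of a strong unstable leaf of $\Phi_\theta$, and taking values in $E^s\oplus E^u$, is tangent to that leaf.

**Proposition 1.1.** *Given $f$, assumption (A0) holds for a $C^\infty$-dense set of $\omega$. If $f$ does not depend on $\theta$, the same is true among the functions $\omega(x)$.*

**Theorem 1.2.** *If $\omega_0$ satisfies (A0), there are $r_*$ and $\delta>0$ such that the conclusions of the Main Theorem hold for all smooth $\omega$ with $\|\omega-\omega_0\|_{C^{r_*}}<\delta$.*

These two statements give the Main Theorem. The proof also gives a result with no small parameter.

**Theorem 1.3.** *Let $\Phi(x,y)=(f_0(x),y+\omega_0(x))$ act on $M\times\mathbb T$ and satisfy (A0). For some $r_*$, every smooth diffeomorphism in a $C^{r_*}$-neighbourhood of $\Phi$ has a unique physical measure, whose basin has full volume. It satisfies (1.1) with constants uniform in the neighbourhood.*

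### 1.3. Remarks about the assumptions

Assumption (A0) says that $E^s\oplus E^u$ has no smooth transverse direction along unstable leaves. It belongs to the circle of ideas of Hasselblatt and Wilkinson [13]. It is unchanged when a function of $\theta$ is added to $\omega$. Hence $\Omega^*$ is also dense in the subspace $\{\bar\omega\equiv0\}$.

The fast maps need not preserve volume, and no pinching is required. The centre exponent may be negative, zero or positive.

### 1.4. Remarks about the result

Most results on physical measures of partially hyperbolic diffeomorphisms rest on a sign for the centre exponent; see for instance [7, 24]. The closest result without one is due to Tsujii and Zhang [23]. They prove exponential convergence to a unique physical measure near the time-one map of a generic volume-preserving Anosov flow in dimension three. Theorem 1.3 is a counterpart with compact centre leaves, in all dimensions and with a possibly dissipative base. I know of no earlier statement of this kind, or of the Main Theorem. For recent work on endomorphisms see [2].

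The cancellation mechanism is Dolgopyat's [6], in a form inspired by Dyatlov and Jin [9]. The use of roughness of the stable bundle comes from Tsujii [21] and Tsujii and Zhang [22]. Proving cancellation outside a set of small covering number is the strategy of Khalil [16], and the count is of Erdős–Kahane type [19].

The new step is in Section 3. It shows that at most times a jet of fixed order at one point controls the distance between *all* the relevant unstable leaves. This takes the place of the one-dimensional normal forms available in dimension three.

### 1.5. Outline and conventions

Section 2 turns the dynamics into a Markov chain of standard pairs. Sections 3 and 4 show that this chain damps high frequencies in the centre direction. Section 5 deduces a Lasota–Yorke inequality that is uniform in $\varepsilon$. Sections 6 and 7 give the rates. Proposition 1.1 is proved in the appendix.

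The letters $c,C$ denote positive constants that may change from line to line. We write $o(1)$ for a quantity tending to zero with $\delta$. The integer $r_*$ is chosen large enough for the finitely many estimates that use it, and $\delta$ is chosen after it.

## 2. Hyperbolicity and standard pairs

### 2.1. Rescaling

For Theorem 1.2 put $y=\theta/\varepsilon$ and $L=1/\varepsilon$, and assume $\varepsilon<\delta$. Then $F_\varepsilon$ becomes
$$F(x,y)=(f(x,\varepsilon y),\ y+\omega(x,\varepsilon y))\qquad\text{on } M\times\mathbb R/L\mathbb Z.$$
For Theorem 1.3 put $L=1$ and let $F$ be $\delta$-close to $\Phi$. We lift $y$ to $\mathbb R$ when convenient.

In both settings $F$ is locally $O(\delta)$-close in $C^{r_*}$ to a frozen map of $\omega_0$. It is therefore partially hyperbolic with uniform constants, and it multiplies centre lengths, measured by $dy$, by $1+o(1)$. We use an adapted metric and fix $K\ge1$ with $\|DF^{\pm1}\|\le e^K$.

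### 2.2. Standard pairs

The maps $F_0$ and $\Phi$ are normally hyperbolic to foliations by circles. These are plaque expansive because $f_0$ is expansive. By the persistence theorem [15, Theorem 7.1], $F$ has an invariant centre foliation by circles and acts on the space of leaves as $f_0$.

Fix a fine Markov partition for $f_0$ [1]. A centre leaf is coded by a *past* $b=(\dots,b_{-1},b_0)$ and a *future* $a=(a_1,a_2,\dots)$. All concatenations below are understood to be admissible.

For each symbol $i$ fix a reference past ending in $i$ and a reference future $a^i$. A *state* is a pair $s=(b,y)$; the space of states is $S$. Let $i=b_0$ and start at the point with coordinate $y$ on the reference leaf of $i$. Move along the strong stable leaf to the centre leaf $(b,a^i)$, and then along the strong unstable leaf to the centre leaf $(b,a)$. Call the resulting point $p_s(a)$.

The set $W_s=\{p_s(a)\}_a$ is a piece of unstable leaf and is the closure of its interior. Let $\mu_s$ be the probability on $W_s$ with the usual smooth density, whose ratio at $p,p'$ is $\prod_{k\ge1}J^u(F^{-k}p')/J^u(F^{-k}p)$. These are our standard pairs. For a word $w$ of length $t$,
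$$F^tp_s(wa)=p_{sw}(a),\qquad sw=(bw,g_{b,w}(y)),\qquad F^t_*\mu_s=\sum_{|w|=t}P_s(w)\mu_{sw}.$$
This defines a Markov chain $(s_t)$ with operator $\mathcal Pu(s)=\sum_iP_s(i)u(si)$.

Two states with the same last symbol are *matched along* $a$ if $p_s(a)$ and $p_{s'}(a)$ lie on one local strong stable leaf. We write this as $y=H^a_{b',b}(y')$. By construction,
$$H^{a^i}_{b',b}=\mathrm{id},\qquad H^a_{b'',b}=H^a_{b',b}H^a_{b'',b'},\qquad H^{wa}_{b',b}=g_{b,w}^{-1}H^a_{b'w,bw}\,g_{b',w}.\tag{2.1}$$

We work in exponential charts at the points $p_{s_*}(a^i)$, with axes $E^u$ and $E^s\oplus E^c$. In the chart of $s_*$, the unstable leaf of a nearby state $s$ is the graph of a function $G_s$ on a fixed ball $U$. The set $W_s$ lies over the ball of half the radius. We write $z_s(a)\in U$ for the abscissa of $p_s(a)$.

Let $\lambda\in(e^{-1},1)$ be close enough to $1$. If $b,b'$ share exactly their last $m$ symbols, put $d(s,s')=\max\{\lambda^m,|y-y'|\}$.

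**Lemma 2.1.** *There are $\alpha,p_0>0$ such that, with $m$ as above:*

- *(a) $p_0^{|w|}\le P_s(w)\le C\lambda^{|w|}$, and $P_s(i)$ is $\alpha$-Hölder in $s$.*
- *(b) $|g_{b,i}(y)-y|\le C$ and $g'_{b,i}=1+o(1)$. As functions of $s$, $g_{b,i}(y)$ is Lipschitz and $g'_{b,i}(y)$ is $\alpha$-Hölder.*
- *(c) $\|H^a_{b',b}-\mathrm{id}\|_{C^1}\le C\lambda^m$. Changing $a$ after its $k$-th symbol changes $H^a_{b',b}$ by at most $C\lambda^k$.*
- *(d) The $G_s$ are bounded in $C^{r_*}$. Moreover $\|G_s-G_{s'}\|_{C^0}\le Cd(s,s')$ and $\|\partial_yG_{(b,y)}-\partial_yG_{(b',y)}\|_{C^0}\le C\lambda^m$.*

*Proof.* The invariant bundles are uniformly Hölder, and the strong leaves are uniformly smooth [15]. The strong holonomies between centre leaves are $C^1$ [20, Theorem B]. Their derivatives are convergent products of ratios of centre derivatives along two asymptotic orbits. They are therefore $1+o(1)$, and Hölder in both endpoints. Centre leaves whose codes agree from time $-m$ to time $m$ are exponentially close. These facts give (b)–(d), and bounded distortion gives the bounds in (a).

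For the Hölder continuity in (a) we also need that the $h$-neighbourhood of $\partial W_s$ in its leaf has measure $O(h^c)$. A point of this neighbourhood stays near the stable boundary of the partition for $c\log h^{-1}$ iterates. It thus avoids a fixed open set, which every standard pair enters with definite probability in bounded time. This proves the bound. ∎

It follows that, for $|w|=t$ and states with the same last symbol,
$$d(sw,s'w)\le Ce^{o(1)t}d(s,s'),\qquad \Big|\log\frac{P_s(w)}{P_{s'}(w)}\Big|+\Big|\log\frac{g'_{b,w}(y)}{g'_{b',w}(y')}\Big|\le Cte^{o(1)t}d(s,s')^\alpha.\tag{2.2}$$
For $B\in C^1$ the function $u_B(s)=\mu_s(B)$ is Hölder, and $\mu_s(B\circ F^n)=\mathcal P^nu_B(s)$.

### 2.3. Differences of unstable leaves

Along a word $w$ we use the charts of the states $s_*w$. Let $\sigma$ be the difference of two nearby graphs, and let $\psi:U\to U$ be the inverse branch of $F$ along the first. By the mean value theorem, the difference of the image graphs is
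$$(\mathsf B\sigma)\circ\psi.\tag{2.3}$$
The matrix function $\mathsf B$ has bounded derivatives. Up to the $C^1$ distance of the graphs from $G_{s_*}$, it is the action of $DF$ on the normal bundle of that leaf.

A composition $\psi^m$ of $m$ inverse branches has all derivatives $O(\lambda^m)$. Hence the difference $\sigma_m$ after $m$ steps satisfies
$$\|\sigma_m\|_{C^r(U)}\le C_r\Lambda^m\sum_{j\le r}\lambda^{jm}\sup_{\psi^m(U)}|D^j\sigma|,\tag{2.4}$$
with $\Lambda$ independent of $r$.

**Lemma 2.2.** *Let $s,s'$ be nearby states with the same last symbol, and let $\sigma=G_{s'}-G_s$. Then $|H^a_{b',b}(y')-y|\le C\|\sigma\|_{C^0}$, and*
$$H^a_{b',b}(y')-y=\ell_s(a)\,\sigma(z_s(a))+O(\|\sigma\|_{C^1}^{1+\alpha}).$$
*Here $\ell_s(a)$ is the covector at $p_s(a)$ that kills $E^s\oplus E^u$ and equals $1$ on $\partial_yp_s(a)$, applied to vertical vectors of the chart.*

*Given $n<r$ with $r>r_0$, and given $R$, there is $c_R>0$ such that the following holds for small $\delta$. If a function $\sigma\in C^r(U)$ satisfies $\|\sigma\|_{C^r}\le R|j^n\sigma(z_s(a))|$ for some $a$, where $j^n$ denotes the $n$-jet, then*
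$$\sup_{a}|\ell_s(a)\sigma(z_s(a))|\ge c_R\|\sigma\|_{C^r}.$$

*Proof.* The points $q=p_s(a)$ and $q'=p_{s'}(a)$ lie in one centre-stable leaf, which is transverse to the graphs. So $|q'-q|\le C|\sigma(z_s(a))|$, and the first bound follows.

Up to $O(\|\sigma\|_{C^1}^{1+\alpha})$, the vector $q'-q$ equals $(0,\sigma(z_s(a)))$ plus a vector of $E^u(q)$. With the same error it equals $(H^a_{b',b}(y')-y)\,\partial_yp_s(a)$ plus a vector of $E^s(q)$. Applying $\ell_s(a)$ gives the formula.

If the last assertion fails, take counterexamples with $\delta\to0$ and $\|\sigma\|_{C^r}=1$. Along a subsequence, the maps and the sets $W_s$ converge to those of a frozen map, and $\sigma$ converges in $C^{r-1}$. The limit has a non-zero $n$-jet at a point of the limiting set $W_s$, so it does not vanish identically on the interior. It defines there a $C^{r-1}$ field in $E^s\oplus E^u$ that is not tangent to the leaf. This contradicts (A0). ∎

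## 3. Cells and jets

In Sections 3 and 4, $\xi$ is a large frequency and $T=\lceil5\log\xi/|\log\lambda|\rceil$. We write $\varsigma$ for a positive exponent, not always the same, that can be made arbitrarily small by taking $\delta$ small and $\xi$ large.

Put $c_0=|\log\lambda|/(8K)$. Fix $\gamma>0$ with $12K\gamma\le1$ and $\gamma|\log p_0|\le c_0/2$.

Let $w^0$ be a word of length $\lceil\gamma\log\xi\rceil$ and let $I$ be an interval of length $\lambda^{|w^0|/2}$. The set
$$\mathcal C=\{(b,y):\ b\text{ ends with }w^0,\ y\in3I\}$$
is called a *cell*. Fix $s_*\in\mathcal C$, use the charts along its trajectories, and write $P_*=P_{s_*}$. By (2.2) there is $\gamma_*\in(0,\alpha]$ such that, for $s\in\mathcal C$ and $|w|\le4T$,
$$\frac{P_s(w)}{P_*(w)}=1+O(\xi^{-\gamma_*}),\qquad\frac{g'_{b,w}(y)}{g'_{b_*,w}(y_*)}=1+O(\xi^{-\gamma_*}),\qquad\|G_{sw}-G_{s_*w}\|_{C^0}\le\xi^{-\gamma_*}.\tag{3.1}$$
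We also take $\gamma_*$ so small that the bounds $C\lambda^m$ of Lemma 2.1 are at most $\xi^{-\gamma_*}$ for pasts ending with $w^0$.

**Lemma 3.1.** *There is $n_*$ with the following property. For every cell and every $w$ with $\gamma\log\xi\le|w|\le4T$, there is a linear space $\mathcal V_w\subset C^0(U)$ of dimension at most $n_*$ that contains each $G_{sw}-G_{s_*w}$, $s\in\mathcal C$, up to an error $\xi^{-2}$.*

*Proof.* Let $t=|w|$. All the sets $\psi^t(U)$ lie in one ball of radius $\xi^{-c}$. On it, $G_s-G_{s_*}$ is within $\xi^{-3}$ of a Taylor polynomial $Q_s$ of fixed degree. By interpolation, the coefficients of $Q_s$ are $O(\xi^{-\gamma_*/2})$.

For polynomials $Q$ of this degree and size, let $\Gamma_t(\cdot,Q)$ be the image of the graph $G_{s_*}+Q$ after $t$ steps. The action of $DF^t$ normal to unstable leaves has norm at most $Ce^{o(1)t}$. So the products of the matrices $\mathsf B$ in (2.3) are bounded by $\xi^\varsigma$, and $G_{sw}$ is within $\xi^{\varsigma-3}$ of $\Gamma_t(\cdot,Q_s)$.

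Now differentiate the graph transform. The derivative $\partial_z^i\partial_Q^j\Gamma_t$ satisfies the linear recursion (2.3), multiplied by $i$ contracting factors $D\psi$, with a source term. The source is a polynomial in derivatives of no greater total order that precede it in the lexicographic order of $(j,i)$. By induction, all derivatives up to any fixed order are bounded by $\xi^\varsigma$.

Expand $\Gamma_t$ at $Q=0$ to order $\lceil6/\gamma_*\rceil$. The remainder is at most $\xi^{\varsigma-3}$. Take for $\mathcal V_w$ the span of the Taylor coefficients. ∎

Fix a future $a$ and let $w$ consist of its first $t$ symbols. For $s\in\mathcal C$, let $z_t(s)$ be the abscissa of $F^tp_s(a)$. For $r>\max\{n_*,r_0\}$ define
$$\mathsf A_t(s,s')=\|G_{sw}-G_{s'w}\|_{C^r(U)}.$$
Let $\mathsf J_t(s,s')$ be the Euclidean distance between $\big(z_t(s),\,j^{n_*}G_{sw}(z_t(s))\big)$ and the same vector for $s'$.

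The two base points lie in one centre-stable leaf, and $F$ acts on jets of submanifolds by a diffeomorphism. Therefore
$$\mathsf J_t\asymp|j^{n_*}(G_{sw}-G_{s'w})(z_t(s))|,\qquad e^{-K_*}\mathsf J_t\le\mathsf J_{t+1}\le e^{K_*}\mathsf J_t.\tag{3.2}$$
The constant $K_*$ depends on $n_*$ but not on $r$.

**Proposition 3.2.** *Let $0<\epsilon<\gamma$. There are $r,m_1,R_*$ such that every cell admits a function $D(w)$ with the properties below. It is defined on words whose length lies in $[\gamma\log\xi,4T]$ and is a multiple of $m_1$; we write $D_t$ for its value at time $t$.*

- *(a) $\mathsf A_t\le D(w)(\mathsf J_t+\xi^{-2})$ on $\mathcal C\times\mathcal C$, for every future beginning with $w$, where $t=|w|$.*
- *(b) $P_*(D_{t'}>x\mid w)\le Cx^{-c}$ whenever $t'\ge|w|+\epsilon\log\xi$.*
- *(c) Let $m$ be a fixed multiple of $m_1$, let $N=\lceil T/m\rceil$ and let $|w|\le2T$. Given $w$, the probability that $D_{|w|+km}>R_*$ for more than $2\epsilon N$ of the indices $k<N$ is at most $Ce^{-N}$.*

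*Proof.* **Step 1: Wronskians.** Let $\mathcal V$ be a space of vector-valued polynomials of degree less than $r$, with $\dim\mathcal V\le n_*$. Then $Q\mapsto j^{n_*}Q(x)$ is injective on $\mathcal V$ for almost every $x$.

To see this, restrict to an open set where the maps $j^k$, $k\le n_*$, have constant rank. Suppose the kernels of $j^k$ and $j^{k+1}$ coincide there. Differentiating a section of the kernel shows that the kernel does not depend on $x$. Its elements then vanish on an open set, so it is zero. Hence the ranks increase strictly until they reach $\dim\mathcal V$.

Fix a large ball $U_0$ and put
$$\mathfrak w(x)=\min\{|j^{n_*}Q(x)|:\ Q\in\mathcal V,\ \|Q\|_{C^r(U_0)}=1\}.$$
This function is uniformly Lipschitz. By compactness of the Grassmannians, for each $\epsilon_1$ there is $\rho$ such that $\mathrm{Leb}\{x\in U_0:\mathfrak w(x)\le2/\rho\}\le\epsilon_1$ for every $\mathcal V$.

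**Step 2: one block.** Fix $w$ of length $t$ and a large integer $m_0$. Tile $U$ by cubes of side $\lambda^{m_0}$, and rescale each to a unit cube at the centre of $U_0$. Let $\Pi$ be a linear projection of $C^0(U_0)$ onto the polynomials of degree less than $r$. On each cube, apply Step 1 to the image under $\Pi$ of the rescaled space $\mathcal V_w$.

Let $\mathcal E$ be the set of continuations of $w$, of length $2m_0$, that are compatible with $\mathfrak w(z_t(s))\le1/\rho$ for some $s\in\mathcal C$. Such a continuation determines all the rescaled points $z_t(s)$ up to $C\lambda^{m_0}$. For large $m_0$ it therefore forces $\mathfrak w(z_t(s_*))\le2/\rho$. Thus $P_*(\mathcal E\mid w)\le C\epsilon_1$.

Let $\tilde\sigma$ be the rescaled difference $G_{sw}-G_{s'w}$ on the cube of $z_t(s)$. By Taylor's formula, $\|\tilde\sigma-\Pi\tilde\sigma\|_{C^r}\le C\lambda^{rm_0}\mathsf A_t$. Outside $\mathcal E$, Lemma 3.1 and (3.2) give
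$$\|\Pi\tilde\sigma\|_{C^r}\le C\rho\,(\mathsf J_t+\xi^{-2}+\lambda^{rm_0}\mathsf A_t).$$
By (2.4), $\mathsf A_{t+m_0}$ is at most $C\Lambda^{m_0}$ times the right-hand side.

Put $\mathsf D_t=\sup_{s,s'}\mathsf A_t/(\mathsf J_t+\xi^{-2})$, $m_1=2m_0$ and $K'=2(K_*+\log\Lambda)+1$. Using (2.4) and (3.2) again, we get for large $m_0$
$$\mathsf D_{t+m_1}\le\begin{cases}e^{K'm_0}\,\mathsf D_t&\text{on }\mathcal E,\\ e^{K'm_0}(1+\lambda^{rm_0}\mathsf D_t)&\text{outside }\mathcal E.\end{cases}$$
We always have $\mathsf D_t\le C\xi^2$. Define $D$ by this recursion with equality, started at $C\xi^2$ and truncated at that value. Then (a) holds.

**Step 3: iteration.** The process $Y=D^{1/m_0}$ satisfies
$$E[Y_{t+m_1}\mid w]\le\vartheta Y_t+e^{K'},\qquad\vartheta=e^{K'}(C\epsilon_1+\lambda^r).$$
Since $K'$ does not depend on $r$, we can choose $r$ and then $\epsilon_1$ so that $\vartheta\le e^{-5/\epsilon}$. As $Y\le C\xi^{2/m_0}$, the conditional mean of $Y$ is bounded after $\epsilon\log\xi$ steps. This gives (b).

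For (c), discard the first $\lceil\epsilon\log\xi/m\rceil\le\epsilon N$ indices, and put $Y'=Y+2e^{K'}$. Over $m$ steps, the conditional mean of $Y'$ is multiplied by at most $3$. It is multiplied by at most $2\vartheta$ when $D>R_*:=(4e^{K'}/\vartheta)^{m_0}$. The resulting supermartingale bounds the probability of $\epsilon N$ such indices by $C3^N\vartheta^{\epsilon N}\le Ce^{-N}$. ∎

## 4. Cancellation in the centre direction

The aim of this section is the following estimate.

**Proposition 4.1.** *Let $u(b,y)$ depend on $b$ only through its last $T$ symbols, and have Fourier spectrum in $y$ contained in $\xi/2\le|\eta|\le2\xi$. Then*
$$\|\mathcal P^nu\|_\infty\le\xi^{-c}\|u\|_\infty\qquad\text{for all }n\ge CT.$$

### 4.1. Flat phases

Fix a cell, and let $E_w$ denote expectation under $P_*(\cdot\mid w)$. Put $\lambda_1=\lambda^{\gamma_*/20}$. For a function $g$ of the futures beginning with $w$, let
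$$|g|_w=\sup_{w'}\lambda_1^{-|w'|}\operatorname{osc}_{ww'}g,\qquad\|g\|_w=\sup|g|+|g|_w.$$
The supremum is over all finite words $w'$, including the empty one, and $\operatorname{osc}_{ww'}$ is the oscillation over the futures beginning with $ww'$.

Fix an amplitude $v$ with $|v|\le1$. For a real phase $\phi$ set
$$h_\phi(w)=\sup_{\|g\|_w\le1}|E_w[g\,v\,e^{i\phi}]|\le1.$$
Fix $m$ with $\lambda_1^m\le1/2$, and a small $c_f>0$. Let $\Sigma^2$ be the $P_*(\cdot\mid w)$-average of $h_\phi(ww')^2$ over the words $w'$ of length $m$. Then $h_\phi(w)\le\Sigma$. Call $\phi$ *flat at $w$* if $h_\phi(w)^2>(1-c_f)\Sigma^2$. Iterating over $N$ blocks gives
$$|E_w[ve^{i\phi}]|^2\le E_w\big[(1-c_f)^{\#\{k<N:\ \phi\text{ is not flat at time }|w|+km\}}\big].\tag{4.1}$$

**Lemma 4.2.** *Suppose that $\phi$ and $\phi'$ are both flat at $w$, and that $\chi=\phi'-\phi$ satisfies $|\chi|_w\le1$. Then, with an absolute constant $C$,*
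$$\operatorname{osc}_w\chi\le C\big(\lambda_1^m|\chi|_w+\sqrt{c_f}\,p_0^{-m}\big).$$

*Proof.* We may assume that $\epsilon_2=\sqrt{c_f}\,p_0^{-m}$ is small. Let $g$ witness the flatness of $\phi$. Since $\|g\|_{ww'}\le1-|g|_w/2$, we must have $|g|_w\le2c_f$. So $g$ is within $4c_f$ of a constant in norm.

Hence $Z=E_w[ve^{i\phi}]$ satisfies $|Z|\ge(1-5c_f)\Sigma$. With $Z_{w'}=E_{ww'}[ve^{i\phi}]$,
$$\sum_{w'}P_*(w'\mid w)\Big(|Z_{w'}-Z|^2+h_\phi(ww')^2-|Z_{w'}|^2\Big)=\Sigma^2-|Z|^2\le10c_f\Sigma^2.$$
Thus $Z_{w'}=Z(1+O(\epsilon_2))$ and $h_\phi(ww')\le3|Z|$ for every $w'$. The same holds for the quantities $Z',Z'_{w'}$ attached to $\phi'$.

For any future $a$ beginning with $ww'$, the definition of $h_\phi$ gives
$$Z'_{w'}=e^{i\chi(a)}Z_{w'}+O(\lambda_1^m|\chi|_w|Z|).$$
Therefore $e^{i\chi(a)}=Z'/Z+O(\epsilon_2+\lambda_1^m|\chi|_w)$ for all $a$. As $\operatorname{osc}_w\chi\le1$, the lemma follows. ∎

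### 4.2. Rich states

Let $\pi$ be a finitely supported probability on the pasts ending with $w^0$. Call $\pi$ *spread* if, for every $s$ and $a$, it gives mass at most $\xi^{-c_0}$ to the pasts whose point on the local strong stable leaf of $p_s(a)$ is within $\xi^{-1/2}$ of $p_s(a)$. Fix a spread $\pi$, and put $\kappa=\gamma_*/100$.

On pasts define
$$\varrho_{w,y}(b,b')=\|G_{(bw,y)}-G_{(b'w,y)}\|_{C^0},$$
and let $B_{w,y}(b,\cdot)$ denote its balls. Lemma 2.1(d) gives
$$|\varrho_{w,y}-\varrho_{w,y'}|\le\xi^{-\gamma_*}|y-y'|.\tag{4.2}$$
Suppose that $(bw,y)$ and $(b'w,y')$ are matched along some future. Apply the first bound of Lemma 2.2 to that future and to the reference future. It shows that $|y-y'|$ is bounded by a multiple of each side of
$$\|G_{(bw,y)}-G_{(b'w,y')}\|_{C^0}\asymp\varrho_{w,y}(b,b'),\tag{4.3}$$
and (4.3) then follows from Lemma 2.1(d).

Choose multiples $t_0<\dots<t_{j_*}$ of $m_1$ with
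$$2\gamma\log\xi+m_1\le t_0\le3\gamma\log\xi,\qquad T\le t_{j_*}\le2T,\qquad t_{j+1}-t_j\le\frac{\kappa\log\xi}{2K_*}.$$
The number $j_*$ can be taken independent of $\xi$ and $m_1$. Put $c_1=c_0/(2j_*)$. The number $\epsilon$ of Proposition 3.2 will be chosen in terms of $c_1$ and $n_*$.

A state $(bw,y)$ with $|w|=t_j$ is *rich* if $D(w)\le\xi^{\kappa/2}$ and
$$\pi\big(B_{w,y}(b,\xi^{-1+\kappa})\big)\le\xi^{-c_1}\,\pi\big(B_{w,y}(b,\xi^{-1+3\kappa})\big).$$

**Lemma 4.3.** *Start from $(b,y)$ with $b\in\operatorname{supp}\pi$ and $y\in I$. With probability at least $1-\xi^{-c}$, one of the states $s_{t_j}$ is rich.*

*Proof.* By Proposition 3.2(b) and (3.1), we may assume that $D\le\xi^{\kappa/2}$ at all the times $t_j$. Let $\beta_j$ be the mass of the smaller ball at time $t_j$.

Take $b'$ in that ball at time $t_{j+1}$, and compare $s$ with the state of past $b'$ matched to it along the given future. By (4.3) and interpolation, $\mathsf J_{t_{j+1}}\le\xi^{-1+3\kappa/2}$. By (3.2), $\mathsf J_{t_j}\le\xi^{-1+2\kappa}$. By Proposition 3.2(a) and (4.3), $b'$ lies in the larger ball at time $t_j$.

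If no state is rich, this gives $\beta_{j+1}\le\xi^{c_1}\beta_j$. Since $\lambda^T\le\xi^{-5}$, we have $\beta_{j_*}=1$, and so $\beta_0\ge\xi^{-c_0/2}$. But the pasts counted in $\beta_0$ were at stable distance at most $C\xi^{-1+\kappa+3K\gamma}\le\xi^{-1/2}$ at time $0$. This contradicts the assumption that $\pi$ is spread. ∎

### 4.3. Oscillatory integrals

Fix $w$ of length $t=t_j$. Fix also an interval $I'$, with centre $y_0$ and length $h_0=\xi^{-1+10\kappa}$, that meets one of the sets $g_{b,w}(I)$. Let $\mathcal R$ be the set of $b\in\operatorname{supp}\pi$ for which $(bw,y)$ is rich for some $y\in I'$.

Consider the $\varrho_{w,y_0}$-balls of radius $2\xi^{-1+3\kappa}$. Select disjoint ones $B_l$, with centres $b_l$, greedily in order of decreasing mass. Partition $\mathcal R$ into sets $\mathcal R_l$ so that the ball about each $b\in\mathcal R_l$ meets $B_l$ and has mass at most $\pi(B_l)$. For $b\in\mathcal R_l$ put
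$$\Delta_b(a)=H^a_{bw,b_lw}(y_0)-y_0=O(\xi^{-1+3\kappa}).$$

**Lemma 4.4.** *If $\xi^{1-\kappa/5}\le|\eta|\le\xi^{1+\kappa/5}$, then for every square-integrable $v$,*
$$\int_{\mathcal R_l}|E_w[v\,e^{i\eta\Delta_b}]|^2\,d\pi(b)\le\xi^{-c}\big(\pi(\mathcal R_l)+\pi(B_l)\big)E_w|v|^2.$$

*Proof.* It suffices to treat $|v|\le1$, with $E_w|v|^2$ replaced by $1$. Indeed, if $E_w|v|^2=1$, cut $v$ at a small power of $\xi$; the part above the cut is power-small in $L^1$.

We apply (4.1) to the phases $\eta\Delta_b$, with $N=\lceil T/m\rceil$. The constants $m$ and $c_f$ are chosen in Step 1. Fix a future $a$ after $w$. Call an index $k<N$ *bad* if $D_{t+km}>R_*$. By Proposition 3.2(c), we may assume that at most $2\epsilon N$ indices are bad.

Let $(bw,y_b)$ be matched with $(b_lw,y_0)$ along $a$. Let $\Upsilon_k$ be the centre derivative of the reference trajectory from time $t$ to time $t+km$. Using these matched states, define
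$$d_k(b,b')=|\eta|\,\mathsf J_{t+km}/\Upsilon_k.$$
Each $d_k$ is a Euclidean distance in a space of fixed dimension $n'$. Consecutive ones differ by a factor at most $R=e^{(K_*+1)m}$. Also $d_N\le\xi^{-1/2}$, because $\lambda^T\le\xi^{-5}$.

**Step 1: forbidden distances.** We claim that there is $\delta_1>0$ with the following property. If $k$ is not bad and $b,b'$ are both flat at time $t+km$, then $d_k(b,b')\notin[\delta_1/R,\delta_1]$.

Suppose that $d_k$ is in this interval. Let $s,s'$ be the two matched states at time $t+km$, and put $\sigma=G_{s'}-G_s$. Then $\|\sigma\|_{C^r}\le2R_*\mathsf J_{t+km}$. By Lemma 2.1(c), for all futures,
$$H_{bw,b_lw}(y_b)=y_b+\Delta_b+O(\xi^{-1-\gamma_*/2}).$$
Combine this with (2.1), (3.1) and Lemma 2.2. On the futures that agree with $a$ up to time $t+km$ we obtain
$$\chi:=\eta(\Delta_{b'}-\Delta_b)=\text{const}+\eta\,\Upsilon_k^{-1}\,\ell_s\sigma+e,\qquad\sup|e|\le\xi^{-\gamma_*/4}.$$
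The oscillation of $e$ on a cylinder $j$ symbols deeper is at most $C\xi^2\lambda^j$, again by Lemma 2.1(c). Interpolating the two bounds shows that the seminorm of $e$ is $O(\xi^{-\gamma_*/8})$.

The function $\ell_s\sigma$ is $O(\|\sigma\|_{C^1}^{1+\alpha})$ at the given future, because the states are matched along it. By the last part of Lemma 2.2, its oscillation is at least a constant multiple of $\|\sigma\|_{C^r}$. Hence
$$c_2d_k\le\operatorname{osc}\chi\le|\chi|\le C_2d_k,$$
where $c_2$ and $C_2$ depend on $R_*$ but not on $m$.

Take $\delta_1=\min\{1,1/C_2\}$. Take $m$ with $\lambda_1^m$ much smaller than $c_2/C_2$. Finally take $c_f$ with $\sqrt{c_f}\,p_0^{-m}$ much smaller than $c_2\delta_1/R$. The last display then contradicts Lemma 4.2, which proves the claim.

**Step 2: counting.** Call $b\in\mathcal R_l$ *exceptional* if it fails to be flat for at most $\epsilon N$ indices. Sort the exceptional pasts according to this set of indices. There are at most $e^{C\sqrt\epsilon\,T}$ classes.

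In one class, let $N_k$ be the largest size of a subset whose $d_k$-distances all exceed $\delta_1/R$. Then $N_N=1$. If $k$ is flat for the class and is not bad, Step 1 shows that these distances exceed $\delta_1$, so $N_k\le N_{k+1}$. For the remaining indices, at most $3\epsilon N$ in number, a volume count gives $N_k\le(CR)^{n'}N_{k+1}$.

Thus $N_0\le e^{C\epsilon T}$, with $C$ depending only on $n_*$ and $K_*$. Choose $\epsilon$ small. The exceptional pasts are then covered by $\xi^{c_1/2}$ sets of $\mathsf J_t$-diameter at most $2/|\eta|$.

By Proposition 3.2(a), (4.2) and (4.3), each of these sets has $\varrho_{w,y}$-diameter at most $\xi^{-1+\kappa}$ for every $y\in I'$. By richness and the choice of $B_l$, its mass is at most $\xi^{-c_1}\pi(B_l)$.

Integrating (4.1) over $b$ now gives the bound
$$\big(Ce^{-N}+(1-c_f)^{\epsilon N}\big)\pi(\mathcal R_l)+\xi^{-c_1/2}\pi(B_l).$$
Since $N\ge T/m$, the lemma follows. ∎

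### 4.4. An $L^2$ estimate

Let $\mathcal U(\kappa')$ be the class of functions that depend on the last $T$ symbols of $b$ and have spectrum in $\xi^{1-\kappa'}\le|\eta|\le\xi^{1+\kappa'}$. Put
$$\|u\|_2=\sup_b\ \sup_{|I_0|=1}\|u(b,\cdot)\|_{L^2(I_0)}.$$

We first record a crude bound. Cut a unit interval into $\xi^\varsigma$ pieces on which, by (2.2), each $P_{(b,y)}(w)$ with $|w|\le6T$ is constant up to a factor $2$. Changing variables on each piece gives
$$\int_{I_0}\mathcal P^n(|u|^2)(b,y)\,dy\le\xi^\varsigma\|u\|_2^2\qquad(n\le6T,\ |I_0|=1).\tag{4.4}$$

**Lemma 4.5.** *There is $c_3>0$ such that $\|\mathcal P^{6T}u\|_2\le\xi^{-c_3}\|u\|_2$ for $u\in\mathcal U(\kappa/10)$.*

*Proof.* Define
$$u^\sharp(b,y)=\int\big(|u|^2+\xi^{-2-\kappa}|\partial_yu|^2\big)(b,y+h_0x)\,\frac{dx}{(1+|x|)^2}.$$
By Bernstein's inequality, its integral over any unit interval is at most $C\|u\|_2^2$.

**Step 1: one interval $I'$.** Keep the notation of Section 4.3 and put $Z=\mathcal P^{4T-t}u$. For a future $a$, let $w'$ be its first $4T-t\ge T$ symbols. Let $\Upsilon(a)$ be the reference centre derivative along $w'$, and put
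$$U_a(y)=u\big(b_lww',\ g_{b_lw,w'}(y_0)+\Upsilon(a)(y-y_0)\big).$$
By (2.1) and (3.1), for $b\in\mathcal R_l$ and $y\in I'$,
$$Z(bw,y)=E_w\Big[(1+O(\xi^{-\gamma_*}))\,U_a\big(y+\Delta_b(a)+O(\xi^{-1-\gamma_*/2})\big)\Big].$$

Let $\zeta$ be a Schwartz function with $|\zeta|\ge1$ on $[-1,1]$ and with Fourier transform supported in $[-1,1]$. Put $V_a(y)=\zeta((y-y_0)/h_0)U_a(y)$. The spectrum of $V_a$ lies in the range of Lemma 4.4. Since $|\Delta_b|\le C\xi^{-7\kappa}h_0$, we get
$$\int_{I'}|Z(bw,y)|^2dy\le C\int_{\mathbb R}|E_w[V_a(y+\Delta_b(a))]|^2dy+\xi^{-\kappa}\mathcal I_l,$$
where
$$\mathcal I_l=E_w\int\frac{|U_a|^2+\xi^{-2-\kappa}|U_a'|^2}{(1+|y-y_0|/h_0)^2}\,dy.$$

Apply Plancherel's theorem, and then Lemma 4.4 at each frequency with $v=\widehat{V_a}(\eta)$. This yields
$$\int_{\mathcal R_l}\int_{I'}|Z|^2\,dy\,d\pi\le\xi^{-c}\big(\pi(\mathcal R_l)+\pi(B_l)\big)\mathcal I_l.$$
Shifting $y$ by $\xi^\varsigma h_0$ changes $u^\sharp$ by a factor at most $\xi^\varsigma$. Hence, for every $b\in\mathcal R_l\cup B_l$,
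$$\mathcal I_l\le\xi^\varsigma\int_{I'}\mathcal P^{4T-t}u^\sharp(bw,y)\,dy.$$

**Step 2: one cell.** Each past lies in at most two of the sets $\mathcal R_l\cup B_l$. Sum over $l$, over a tiling by intervals $I'$, and over $w$. Changing variables by means of (3.1) gives
$$\int\!\!\int_IE_{(b,y)}\big[1_{s_t\text{ rich}}\,|Z(s_t)|^2\big]dy\,d\pi\le\xi^{-c}\int\!\!\int_{3I}\mathcal P^{4T}u^\sharp\,dy\,d\pi.$$
Stop the chain at the first rich state. On the event that there is none, use Lemma 4.3 and the Cauchy–Schwarz inequality. We obtain
$$\int\!\!\int_I|\mathcal P^{4T}u|^2dy\,d\pi\le\xi^{-c}\int\!\!\int_{3I}\mathcal P^{4T}(u^\sharp+|u|^2)\,dy\,d\pi.\tag{4.5}$$

**Step 3: producing spread measures.** Fix $b$, and cut a unit interval into $\xi^\varsigma$ pieces as for (4.4). On the piece containing $y_1$, the integral of $|\mathcal P^{6T}u(b,\cdot)|^2$ is at most
$$\xi^\varsigma\sum_{|w|=2T}P_{(b,y_1)}(w)\int_{|y-y_1|\le CT}|\mathcal P^{4T}u(bw,y)|^2dy.$$
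Condition on the suffix $w^0$ of $w$. We check that the conditional law $\pi$ of $bw$ is spread.

Let $k=\lfloor\log\xi/(4K)\rfloor$. A stable ball of radius $\xi^{-1/2}$ is still small after $k$ backward iterates. It therefore meets a bounded number of cylinders defined by the last $k$ symbols. Each has probability at most $C\lambda^k\le C\xi^{-2c_0}$, while the suffix $w^0$ has probability at least $c\,\xi^{-c_0/2}$. So $\pi$ is spread.

Sum (4.5) over intervals $I$ tiling $|y-y_1|\le CT$, and use (4.4). ∎

*Proof of Proposition 4.1.* Let $\kappa'<\kappa''\le\kappa/10$, let $u\in\mathcal U(\kappa')$ with $\|u\|_\infty\le1$, and put $v=\mathcal P^{6T}u$. From (2.2) we have three bounds.

- Changing $b$ before its last $T$ symbols changes $v$ by $O(\xi^{-c})$.
- $|v(b,y+h)-v(b,y)|\le\xi^\varsigma(|h|^\alpha+|h|\xi^{1+\kappa'})$.
- The mean of $v(b,\cdot)$ on an interval of length $h\le1$ is at most $\xi^\varsigma(h^\alpha+\xi^{-1+\kappa'}/h)$. This is because $u$ has a primitive of size $O(\xi^{-1+\kappa'})$.

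Let $\mathcal Q$ truncate the past to $T$ symbols and apply a smooth Fourier cutoff to the band of $\mathcal U(\kappa'')$. It is bounded for both $\|\cdot\|_\infty$ and $\|\cdot\|_2$. The three bounds, the last with $h=\xi^{-1+(\kappa'+\kappa'')/2}$, give $\|v-\mathcal Qv\|_\infty\le\xi^{-c}$. Here $c$ depends on $\kappa''-\kappa'$, and we take $\varsigma$ small accordingly.

Now let $u_0$ be as in the proposition, with $\|u_0\|_\infty\le1$, and put $k=\lceil3/c_3\rceil$. Define $u_{j+1}=\mathcal Q_j\mathcal P^{6T}u_j$ using $k$ nested bands inside that of $\mathcal U(\kappa/10)$. Lemma 4.5 gives $\|u_k\|_2\le C\xi^{-3}$, and Bernstein's inequality gives $\|u_k\|_\infty\le C\xi^{-2}$. Since $\mathcal P$ contracts the supremum norm, $\|\mathcal P^{6kT}u_0-u_k\|_\infty\le C\xi^{-c}$. ∎

## 5. Physical measures

Write $\mathfrak o(u;j)=\sup\{|u(s)-u(s')|:d(s,s')\le e^{-j}\}$.

**Lemma 5.1.** *There are $c_4$ and $C_4$ such that, for all large integers $j$,*
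$$\mathfrak o(\mathcal P^{C_4j}u;j)\le e^{-c_4j}\operatorname{osc}u+C\,\mathfrak o(u;2j).$$

*Proof.* Subtract a constant, so that $\|u\|_\infty\le\operatorname{osc}u$. Truncate the past to $\lceil2j/|\log\lambda|\rceil$ symbols and smoothly remove the frequencies above $e^{2j}$. This changes $u$ by at most $C\mathfrak o(u;2j)$.

Split what remains into a part with frequencies below $e^{j/2}$ and $O(j)$ dyadic parts. Proposition 4.1 applies to each dyadic part. The low part has Lipschitz constant $Ce^{j/2}\operatorname{osc}u$ in $y$. By (2.2), its image under $\mathcal P^{C_4j}$ varies by at most $e^{-cj}\operatorname{osc}u$ over distances $e^{-j}$. ∎

Fix a small $\beta>0$, put $\beta'=\beta/(2C_4)$, and fix a large $j_0$. Define
$$[u]=\sup_{j\ge j_0}\ \sup_{0\le n\le C_4j}e^{\beta j+\beta'n}\,\mathfrak o(\mathcal P^nu;j),\qquad\|u\|_{\mathcal B}=\|u\|_\infty+[u].$$
By (2.2), the resulting Banach space satisfies $C^{3\beta}(S)\subset\mathcal B\subset C^\beta(S)$, with uniform constants. In particular $\|u_B\|_{\mathcal B}\le C\|B\|_{C^1}$.

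**Proposition 5.2.** *For all $n\ge0$ and $j\ge j_0$,*
$$\mathfrak o(\mathcal P^nu;j)\le2e^{-c_4j}\operatorname{osc}u+e^{-\beta j-\beta'n}[u].\tag{5.1}$$
*Consequently,*
$$[\mathcal P^nu]\le e^{-\beta'n}[u]+2\operatorname{osc}u.\tag{5.2}$$

*Proof.* For $n\le C_4j$, (5.1) follows from the definition of $[u]$. For larger $n$, apply Lemma 5.1 to $\mathcal P^{n-C_4j}u$ and use induction on $n$. The left-hand side is then at most
$$\big(e^{-c_4j}+2Ce^{-2c_4j}\big)\operatorname{osc}u+Ce^{-\beta j/2}e^{-\beta j-\beta'n}[u].$$
This closes the induction if $j_0$ is large. Substituting (5.1) in the definition of $[\,\cdot\,]$ gives (5.2), provided $3\beta/2\le c_4$. ∎

We will also use a local form of (5.1). There is $d_0>0$ such that, for real $u$, $m\ge1$ and $d(s,s')\le d_0$,
$$|\mathcal P^mu(s)-\mathcal P^mu(s')|\le\tfrac14\operatorname{osc}_{S(s,m)}u+Ce^{-cm}\big(\operatorname{osc}u+[u]\big).\tag{5.3}$$
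Here $S(s,m)$ is the set of states within $Cm$ of $s$ in the coordinate $y$. To prove this, truncate $u$ at its supremum and infimum on $S(s,m)$. That changes neither term on the left and does not increase the $C^\beta$ seminorm. Then apply (5.1) with $\beta/3$ in place of $\beta$.

*Proof of the first assertion of the Main Theorem.* The space $\mathcal B$ is dense and compactly embedded in $C^0(S)$. By (5.2) and Hennion's theorem [14], $\mathcal P$ is quasi-compact on $\mathcal B$. As $\mathcal P$ is a Markov operator, its peripheral eigenvalues are semisimple roots of unity.

So for some $k$, the powers $\mathcal P^{kn}$ converge exponentially to a Markov projection of finite rank,
$$\Pi u=\sum_i\hat\nu_i(u)\,e_i.$$
The $\hat\nu_i$ are probabilities, $e_i\ge0$, $\sum_ie_i=1$, and $e_i=1$ on the support of $\hat\nu_i$. Put $\nu_i=\int\mu_s\,d\hat\nu_i$.

For $u\in\mathcal B$ we can write $u-\Pi u=(1-\mathcal P^k)v$ with $v$ bounded. By the martingale law of large numbers, the averages of $u(s_{kn})$ converge almost surely to $\sum_i\hat\nu_i(u)\lim_ne_i(s_{kn})$. This extends to all continuous $u$. The choice $u=e_i(1-e_i)$ shows that each of these limits is $0$ or $1$.

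If $B$ is continuous, then $B(F^np)$ is uniformly close to a continuous function of $s_{n+m}$ when $m$ is large. So $\mu_s$-almost every point lies in the $F^k$-basin of some $\nu_i$, and the basin of $\nu_i$ has $\mu_s$-measure at least $e_i(s)$. Absolute continuity of the unstable foliation now shows that the basins have positive volume and cover almost every point.

Finally, the conditional measures of $\nu_i$ and of Lebesgue measure on the sets $W_s$ have uniformly Hölder densities with respect to $\mu_s$. Replace $A$ and these densities by constants on cylinders of length about $n/2$; the error is exponentially small. What remains is an average of values of $\mathcal P^{n'}u_B$ with $n'\ge n/2$. This proves exponential mixing of $\nu_i$ for $F^k$. ∎

The same argument shows that uniqueness and (1.1) follow from a bound
$$\operatorname{osc}\mathcal P^nu\le C_\varepsilon e^{-c_\varepsilon n}\|u\|_{\mathcal B}.\tag{5.4}$$
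The next two sections prove this bound.

## 6. Averaged motion

### 6.1. Steering

**Lemma 6.1.** *Given $R$ and $d_1>0$ there is $N$ such that the following holds for small $\delta$. Let $|y-y'|\le R$ and $|x|\le R$. Then the states $s,s'$ admit continuations of a common length at most $N$ that end with the same $\lceil\log d_1/\log\lambda\rceil$ symbols, and whose coordinates differ by $x$ up to an error $d_1$.*

*Proof.* By compactness and continuity it is enough to treat one frozen map. Then each $g_{b,w}$ is a translation. Consider the differences between the Birkhoff sums of $\omega_0$ along two periodic words of equal length. We claim that they generate a dense subgroup of $\mathbb R$.

Suppose not. The coding is boundedly finite-to-one, so the corresponding differences for periodic points of $f_\theta$ lie in some $\tau\mathbb Z$. Pass to an iterate with a fixed point. The smooth Livšic theorem [18] then gives a smooth $\chi:M\to S^1$ for which $dy-\frac{\tau}{2\pi i}\frac{d\chi}{\chi}$ is invariant. The kernel of this smooth form is $E^s\oplus E^u$, which contradicts (A0).

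Choose finitely many pairs of loops, closed under exchange, whose differences $x_j$ generate a $d_1/4$-dense subgroup. Let the two states go $k_j$ times around the two loops of the $j$-th pair, with fixed connecting words and a common ending. Increasing $k_j$ by $l$ changes the final difference by $lx_j+O(\lambda^{k_j})$. Starting from large $k_j$, we can therefore reach $x$ within $d_1$. ∎

### 6.2. The drift

For the rest of this section $F$ is the rescaled map $F_\varepsilon$.

**Lemma 6.2.** *Let $A(x,\theta)$ be smooth, with $m_\theta(A(\cdot,\theta))=0$ for all $\theta$. Then $|\mu_s(A\circ F^n)|\le C(e^{-cn}+\varepsilon)$ for all $s$ and $n$.*

*Proof.* We use the following results of Gouëzel and Liverani [10, Sections 2 and 4]. The transfer operators of $f_\theta$ have a locally uniform spectral gap on the spaces $\mathcal B^{p,q}$. Differentiation maps $\mathcal B^{p,q}$ to $\mathcal B^{p-1,q+1}$. These spaces contain every measure $\ell$ with smooth compactly supported density on a smooth disc tangent to the unstable cone.

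Write $\|\ell\|$ for the $C^k$ norm of the density, with $k$ fixed and large, and put $A_\theta=A(\cdot,\theta)$. For a smooth vector field $X$ we get
$$|\ell(A_\theta\circ f_\theta^j)|+|\ell(X\cdot\nabla(A_\theta\circ f_\theta^j))|+|\partial_\theta\,\ell(A_\theta\circ f_\theta^j)|\le Ce^{-cj}\|\ell\|.\tag{6.1}$$
The first two bounds come directly from the gap. For the third, put $X_\theta=\partial_\theta f\circ f_\theta^{-1}$. The derivative equals
$$\ell(\partial_\theta A_\theta\circ f_\theta^j)+\sum_{i<j}(f^{i+1}_{\theta*}\ell)\big(X_\theta\cdot\nabla(A_\theta\circ f_\theta^{j-i-1})\big).$$
By the gap this converges exponentially fast, uniformly in $\theta$. Its limit is zero because $\ell(A_\theta\circ f_\theta^j)\to0$ for every $\theta$.

Take a smooth compactly supported $\varphi$ of integral $1$ and put
$$A_j(x,y)=\int\varphi(y-y')\,A_{\varepsilon y'}(f^j_{\varepsilon y'}x)\,dy'.$$
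Then $A_0=A+O(\varepsilon)$. Now let $\ell$ be a smooth density on a bounded piece of an unstable leaf of $F$. On that piece $\theta$ equals a constant $\theta_\ell$ up to $O(\varepsilon)$ in $C^k$.

By (6.1), $|\ell(A_j)|\le Ce^{-cj}\|\ell\|$. Also by (6.1), replacing each occurrence of $\varepsilon y$ and $\varepsilon y'$ in the fast maps and in $A$ by $\theta_\ell$ costs $O(\varepsilon e^{-cj}\|\ell\|)$. After this replacement, $\ell(A_j\circ F)$ and $\ell(A_{j+1})$ both equal $\ell(A_{\theta_\ell}\circ f_{\theta_\ell}^{j+1})$.

By bounded distortion, each $F_*^i\ell$ is a sum of such measures, of total norm $O(\|\ell\|)$. Telescoping gives
$$|\ell(A\circ F^n)|\le C(e^{-cn}+\varepsilon)\|\ell\|.$$

To pass to $\mu_s$, mollify the indicator of $W_s$ at the scales $e^{-i}$. The $i$-th increment is supported within $Ce^{-i}$ of $\partial W_s$, a set of measure $O(e^{-ci})$. After $Ci$ iterates it is a sum of smooth measures of total norm $O(e^{-ci})$. Sum the previous estimate over $i\le n/(2C)$, and bound the rest in total variation. ∎

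Let $\vartheta(\theta)$ have a smooth, positive, periodic derivative. Put $A=\vartheta'(\omega-\bar\omega)$ and
$$X(s)=\mu_s(\vartheta)+\varepsilon\sum_{0\le j<C\log\varepsilon^{-1}}\mu_s(A\circ F^j).$$
Lemma 6.2 and telescoping give
$$X=\vartheta(\varepsilon y)+O(\varepsilon),\qquad\mathcal PX-X=\varepsilon\,(\vartheta'\bar\omega)(\varepsilon y)+O(\varepsilon^2).$$
By Lemma 6.1 there is $N_0$ such that every state has two continuations of length $N_0$ whose values of $X$ differ by at least $\varepsilon$. So the increments of $X$ over $N_0$ steps satisfy, conditionally on the present state,
$$|\Delta X|\le C\varepsilon,\qquad E\,\Delta X=N_0\varepsilon\,\vartheta'\bar\omega+O(\varepsilon^2),\qquad\operatorname{Var}\Delta X\ge c\varepsilon^2.\tag{6.2}$$

**Lemma 6.3.** *Let $\mathcal D_k$ be an adapted process with $0\le\mathcal D_0\le C_0$. Suppose that, while $0<\mathcal D<2C_0$, its increments are $O(h)$, with conditional mean $O(h^2)$ and conditional variance at least $ch^2$. If $h$ is small, then with probability at least $p>0$ it reaches $(-\infty,0]$ within $Ch^{-2}$ steps. Here $p$ and $C$ do not depend on $h$.*

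*Proof.* For large fixed $K_1$, the increments of $e^{-K_1\mathcal D}$ have conditional mean at least $ch^2$ until the exit time $\tau$ from $(0,2C_0)$. Hence $E\tau\le Ch^{-2}$ and $Ee^{-K_1\mathcal D_\tau}\ge e^{-K_1C_0}$. The second inequality bounds the probability of a left exit from below. Conclude with Markov's inequality for $\tau$. ∎

## 7. Coupling

Run two independent copies of the chain. Say that they *meet* when their coordinates are within $R$ of each other modulo $L$, where $R$ is a fixed constant. By Lemma 6.1, after a meeting they come within distance $d_0$ in a bounded time, with probability bounded below.

**Lemma 7.1.** *Suppose that, from any two states, the copies meet by time $T_0\ge1$ with probability at least $p$. Then (5.4) holds with $C_\varepsilon=C$ and $c_\varepsilon=cp/(T_0+\log p^{-1})$.*

*Proof.* The copies come within $d_0$ by time $T_0+C$ with probability at least $p'=cp$. Put $m=\lceil C\log(2/p')\rceil$ and $T_1=T_0+C+m$. On this event apply (5.3), using (5.2) to control the iterates of $u$. This gives
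$$\operatorname{osc}\mathcal P^{T_1}u\le\big(1-\tfrac34p'\big)\operatorname{osc}u+\tfrac{p'}{100}\big(\operatorname{osc}u+[u]\big).$$
Together with (5.2), this shows that $\mathcal P^{T_1}$ contracts $\operatorname{osc}u+\frac{p'}8[u]$ by the factor $1-p'/4$. ∎

*Proof of Theorem 1.3.* Here $L=1$, so any two states meet at time $0$. Apply Lemma 7.1. ∎

*Proof of case (c).* Periodic measures are dense among the invariant measures. So from each state there are words of a fixed length that increase $y$ by at least $1$, and words that decrease it by at least $1$. Steering the two copies towards each other gives $T_0=C/\varepsilon$ and $p=e^{-C/\varepsilon}$ in Lemma 7.1. ∎

*Proof of case (b).* Take $\vartheta'=1/|\bar\omega|$ if $\bar\omega$ has no zeros, and $\vartheta'=1$ if $\bar\omega\equiv0$. In both cases $\vartheta'\bar\omega$ is constant. Choose lifts so that the difference $X-X'$ of the two copies starts between $0$ and $\Theta=\int_{\mathbb T}\vartheta'$.

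By (6.2), Lemma 6.3 applies to this difference with $h=\varepsilon$. When it changes sign, the copies meet. So Lemma 7.1 applies with $T_0=C\varepsilon^{-2}$ and $p$ independent of $\varepsilon$. ∎

**Remark 7.2.** The order $\varepsilon^2$ cannot be improved while $C_\varepsilon$ stays bounded. Indeed, $\mathcal P$ multiplies $e^{2\pi iX/\Theta}$ by a constant of modulus one, up to an error $O(\varepsilon^2)$. Some correlations of smooth functions of $\theta$ therefore stay bounded below for $c\,\varepsilon^{-2}$ steps.

*Proof of case (a).* We follow the weighted argument of Hairer and Mattingly [11].

**Step 1: a Lyapunov function.** Choose $\vartheta$ to be a circle diffeomorphism sending the sink to $0$ and the source to $1/2$. For a large constant $K_2$ put
$$\mathcal L=\log\frac{K_2\varepsilon+\sin^2\pi X}{K_2\varepsilon+\cos^2\pi X},\qquad q=K_2\varepsilon+\sin^22\pi X.$$
The first two derivatives of $\mathcal L$ in $X$ are $O(q^{-1/2})$ and $O(q^{-1})$. So (6.2) gives
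$$E\,\Delta\mathcal L\le-c\varepsilon\,\frac{\sin^22\pi X}{q}+\frac{C\varepsilon^2}{q}.$$
If $K_2$ is large, this is at most $-c\varepsilon$ at distances greater than $\sqrt{K_2\varepsilon}/10$ from both zeros.

Within that distance of the source, $\mathcal L''\le-c/(K_2\varepsilon)$. The variance bound in (6.2) then gives $E\Delta\mathcal L\le-c\varepsilon/K_2$. Everywhere $|\Delta\mathcal L|^2\le C\varepsilon$.

Fix $K_2$. For small $\beta_1>0$, the function $V=e^{\beta_1(\mathcal L-\inf\mathcal L)}$ satisfies
$$\mathcal P^{N_0}V\le(1-c\varepsilon)V+C\varepsilon,\qquad1\le V\le\varepsilon^{-C}.\tag{7.1}$$
Hence $\mathcal P^nV\le C_V(e^{-c\varepsilon n}V+1)$ for all $n$. Each fixed sublevel set of $V$ lies within $O(\sqrt\varepsilon)$ of the sink.

**Step 2: meeting near the sink.** Suppose that $V(s)+V(s')\le8C_V$. Apply Lemma 6.3 to $\pm(X-X')/\sqrt\varepsilon$, with $h=\sqrt\varepsilon$. The copies meet within $C/\varepsilon$ steps with probability bounded below.

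By (7.1) and the maximal inequality, we may also require that $V$ stays below a large constant until they meet. Thus, with probability at least some $p'>0$, the copies come within $d_0$ in $C/\varepsilon$ steps, at a place where $V\le C$.

**Step 3: contraction.** For small $\kappa_1>0$ put
$$\|u\|_V=\sup_{s,s'}\frac{|u(s)-u(s')|}{1+\kappa_1V(s)+\kappa_1V(s')}.$$
Take $T_1=C'/\varepsilon$ with $C'$ large, so that in particular $\mathcal P^{T_1}V\le V/2+C_V$. If $V(s)+V(s')\ge8C_V$, the quotient for $\mathcal P^{T_1}u$ is at most $(1-\kappa_1)\|u\|_V$.

For the other pairs use Step 2, and then (5.3) with $m=C''\log\varepsilon^{-1}$. On the sets $S(\cdot,m)$ that occur, $V$ is bounded. The quotient is therefore at most
$$\big(1-\tfrac34p'+C\kappa_1\big)\|u\|_V+Ce^{-cm}\big(\operatorname{osc}u+[u]\big).$$
We have $\operatorname{osc}u\le\varepsilon^{-C_5}\|u\|_V$ for some $C_5$. Choose $\kappa_1$ small and $C''$ large. Using (5.2) as well, we get
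$$\|\mathcal P^{T_1}u\|_V\le(1-c)\|u\|_V+\varepsilon^{C_5+1}[u],\qquad[\mathcal P^{T_1}u]\le\tfrac14[u]+2\varepsilon^{-C_5}\|u\|_V.$$
So $\mathcal P^{T_1}$ contracts $\|u\|_V+2\varepsilon^{C_5+1}[u]$ by a fixed factor. This gives (5.4) with $c_\varepsilon=c\,\varepsilon$ and $C_\varepsilon=\varepsilon^{-C}$, and completes the proof of Theorem 1.2. ∎

## 8. Conclusions

The centre exponent plays no role above. Frequencies of size $\xi$ lose a power of $\xi$ in time $O(\log\xi)$, while the centre direction distorts them only by $\xi^{o(1)}$. Once (5.2) is known, the rate of mixing is reduced to the meeting time of two independent copies of the slow variable.

Two restrictions remain. First, there is only one slow variable; with several, Lemma 4.4 would have to compare different directions in the centre. Second, (A0) excludes the case where $E^s\oplus E^u$ is smooth. It is natural to ask whether (A0) can be replaced by the condition that no $\omega(\cdot,\theta)$ is cohomologous to a constant. The argument given here does not answer this.

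## Appendix A. Density of (A0)

*Proof of Proposition 1.1.* The unstable leaves of $\Phi_\theta$ are graphs of smooth functions $\Gamma$ over those of $f_\theta$. The bundle $E^s$ is the graph of
$$\tau_\omega(v)=-\sum_{n\ge0}d_x\omega(Df_\theta^nv)$$
over the stable bundle of $f_\theta$. Split a field $X$ on $M$ as $X^s+X^u$. A field $(X,\varphi)$ violates (A0) exactly when $X^s\not\equiv0$ and
$$\varphi=\tau_\omega(X^s)+d\Gamma(X^u).\tag{A.1}$$

Fix $\theta_0$ and a periodic point $q_0$ of $f_{\theta_0}$, of period $k$. Choose $N$ homoclinic points in $W^u_{\rm loc}(q_0)$, on distinct orbits. Around them choose small disjoint balls $U_i$ that meet the closure of these orbits only at their centres.

Let $\theta$ be near $\theta_0$. Let $q$ be close to the continuation of $q_0$, on its local stable manifold. By the inclination lemma, for every large $m$ there are points $z_1,\dots,z_N\in W^u_{\rm loc}(q)$ within $C\lambda^m$ of $q$ with the following property. The forward orbit of $z_i$ meets $\bigcup_jU_j$ only at time $km$, and does so in the middle half of $U_i$.

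For covectors $t=(t_1,\dots,t_N)$ in a bounded set, let $\omega_t$ be $\omega$ plus functions of $x$ supported in the $U_i$. Choose these functions linear in $t$, with differential $t_i$ on the middle half of $U_i$. At $z_i$ we then have
$$\tau_{\omega_t}(v)=\tau_\omega(v)-t_i(Df_\theta^{km}v).$$

Suppose that $\omega_t$ violates (A0) for some $\theta$ near $\theta_0$. Stable manifolds are dense, and $D\Phi_\theta$ preserves (A.1). So we may assume that the violation occurs on a ball about a point $q$ as above, and that $|X^s(q)|=1$. Let the integer $\rho$ bound the $C^{r_0}$ norms of $X,\varphi,\Gamma$ and the inverse radius of the ball.

At $z_i$, equation (A.1) reads
$$t_i\big(Df_\theta^{km}X^s(z_i)\big)=\tau_\omega(X^s(z_i))+d\Gamma(X^u(z_i))-\varphi(z_i).\tag{A.2}$$
For large $m$ the vector on the left has length at least $e^{-K_3m}$, where $K_3$ depends only on $f$ and $k$. Choose $r_0$ with $\lambda^{r_0-1}\le e^{-K_3-1}$. Replacing $X,\varphi,\Gamma$ by their Taylor polynomials at $q$ changes (A.2) by $O(e^{-(K_3+1)m})$.

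The data are now $\theta$, $q$ and the Taylor coefficients. They range over a bounded set whose dimension does not depend on $N$. The terms of (A.2) are Hölder in these data, with constant $O(e^{Cm})$ and with exponent and $C$ independent of $N$.

So there is a net of $O(e^{C_6m})$ data, with $C_6$ independent of $N$, such that each offending $t$ solves all $N$ equations, up to $O(e^{-(K_3+1)m})$, for some point of the net. For a given point of the net, the $i$-th equation confines $t_i$ to a slab of width $O(e^{-m})$. The offending $t$ therefore have measure $O(e^{(C_6-N)m})$.

Take $N>C_6$ and let $m\to\infty$. The offending $t$ form a null set for each $\rho$, and hence for all $\rho$ together. Finally, cover $\mathbb T$ by finitely many of these neighbourhoods, add the corresponding perturbations, and apply Fubini's theorem. Almost every perturbation in the resulting finite-dimensional space satisfies (A0). ∎
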